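\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{eg}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\br}{\bar{\rho}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\ta}{\tilde{a}}
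\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}

\title{A $p$-adic trace formula and a Weyl law for lifts of odd Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\br$ be an odd mod $p$ Galois representation of a totally real field $F$, valued in a split adjoint group $G$, with $p\gg_G0$ unramified in $F$. We consider all crystalline lifts of $\br$ of a fixed level as their weight $\lambda$ varies. Under a finiteness condition in characteristic $p$, the sum over these lifts of any function on the deformation space is the integral of the Weyl character $\chi_\lambda$ against a $p$-adic measure. The number of lifts, with multiplicity, is asymptotic to a constant times $\dim V_\lambda$. When $\br$ has large image and is generic above $p$, we establish the finiteness condition after adding auxiliary primes. The proof uses no automorphic forms and applies to $E_8$.
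\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cO$ be the ring of integers of a finite extension $E/\Q_p$, with uniformizer $\varpi$ and residue field $k$. Let $G$ be a split adjoint semisimple group over $\cO$ of rank $r$, with Lie algebra $\fg$, positive roots $\Phi^+$ and dual group $G^\vee$. Write $\eta$ for half the sum of the positive coroots.

\subsection{The counting problem for odd representations}

Let $F$ be totally real and let $\br\colon\Gamma_F\to G(k)$ be \emph{odd}, so that every complex conjugation fixes a subspace of $\fg$ of dimension $|\Phi^+|$. Extending work of Ramakrishna \cite{Ram} and Patrikis \cite{Pat}, Fakhruddin, Khare and Patrikis \cite{FKP} showed that for large $p$ a sufficiently irreducible $\br$ with suitable local lifts has a geometric lift. This leads to the following question.

\begin{question}\label{question}
Fix the ramification away from $p$. How many crystalline lifts of each weight does $\br$ have, and how are the lifts of different weights related?
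\end{question}

The Fontaine--Mazur and Langlands conjectures suggest an answer. Lifts with Hodge--Tate cocharacter $\lambda+\eta$ should correspond to automorphic forms on $G^\vee$ whose weight is the irreducible representation $V_\lambda$, with character $\chi_\lambda$. On a form of $G^\vee$ that is compact at infinity, the trace of a Hecke operator in weight $\lambda$ is a finite sum $\sum_g c_g\chi_\lambda(g)$ with $c_g$ independent of $\lambda$. One therefore expects the number of lifts to grow like $\dim V_\lambda$. One also expects every congruence modulo $p^n$ among the $\chi_\lambda$ to give a congruence among traces of Frobenius, summed over the lifts.

Galois-cohomological lifting arguments do not reach these predictions. They produce one lift at a time, at a level that depends on the weight. Lifts of fixed level come from potential automorphy, which is available mainly for classical groups. Even for $\mathrm{GL}_2$ over a totally real field, existence and finiteness in all regular weights is recent \cite{EGPZ}. For $E_8$ no general construction is known in either direction between Galois representations and automorphic forms.

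The local counterpart of the first prediction is the Breuil--M\'ezard conjecture \cite{BM,EG}, which compares the special fibres of crystalline lifting rings as cycles. Cases of it for groups of higher rank appear in \cite{Bar,FL,BLL,New}; see also \cite{BGK}. The second prediction is finer, because the cycle of a special fibre does not determine traces modulo $p^2$. This paper proves both predictions for arbitrary $G$, subject to a finiteness condition.

\subsection{Main theorem}

Assume that $p$ is unramified in $F$, and put $K=F\otimes\Q_p$, with Frobenius $\sigma$. Take $E$ large enough to receive all embeddings $\tau$ of $K$. A \emph{weight} is a tuple $\lambda=(\lambda_\tau)_\tau$ of dominant cocharacters of $G$. It defines a representation $V_\lambda=\bigotimes_\tau\tau V_{\lambda_\tau}$ of $G^\vee(\cO_K)$. The fundamental characters give a surjection
\[
G^\vee(\cO_K)\longrightarrow \mf c:=\cO_K^{\,r}
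\]
onto the space of stable conjugacy classes, and $\chi_\lambda$ is a function on $\mf c$.

A \emph{deformation problem} $\cS$ consists of a finite set $S$ of places, containing those above $p$ and those where $\br$ ramifies, and of a choice at each $v\in S$ prime to $p$. We either impose no condition at $v$, or impose a deformation condition whose lifting ring is formally smooth over $\cO$ of relative dimension $\dim G$. In the second case we call $\cS$ smooth at $v$. Nothing is imposed above $p$.

We assume throughout that $H^0(\Gamma_F,\br(\fg))=H^0(\Gamma_F,\br(\fg)(1))=0$. Let $R_\cS$ be the universal deformation ring, and let $R_\cS^\lambda$ be its crystalline quotient with Hodge--Tate cocharacters $\lambda_\tau+\eta$. We call $\cS$ \emph{finite at $p$} if it admits no non-constant deformation over a ring $k'[[t]]$, with $k'/k$ finite, that has finite height at all places above $p$ (Definition \ref{finiteheight}). Finite height lifts lie on the reduced Emerton--Gee stack, and this condition is a form of the expected finiteness of deformation rings of fixed Hodge type; compare \cite{EGPZ}.

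\begin{thmalph}\label{thmA}
Let $p\gg_G0$, let $\br$ be odd, and let $\cS$ be finite at $p$. Then each $R_\cS^\lambda$ is finite over $\cO$. Put $n(\lambda)=\dim_ER_\cS^\lambda[1/p]$.
\begin{enumerate}
\item For every $f\in R_\cS$ there is a unique $\cO$-valued measure $\mu_f$ on $\mf c$ such that
\[
\tr\bigl(f\mid R_\cS^\lambda[1/p]\bigr)=\int_{\mf c}\chi_\lambda\,d\mu_f\qquad\text{for all weights }\lambda .
\]
\item Let $\Sigma$ be the finite set of tuples $(s_\tau)$ of semisimple classes in $G^\vee(\mathbb C)$ such that $s_{\tau\sigma}$ is conjugate to $s_\tau^p$. There are unique complex numbers $m(s)$ such that
\[
n(\lambda)=\sum_{s\in\Sigma}m(s)\chi_\lambda(s)\qquad\text{for all weights }\lambda .
\]
\item Suppose that $\br$ has crystalline lifts of weight $\lambda_0$ locally above $p$. Then $n(\lambda)=0$ unless $\lambda$ and $\lambda_0$ have the same image in $(\prod_\tau\pi_1(G))/(p-\sigma)$. There is a rational number $m>0$ such that, when they do,
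\[
n(\lambda)=m\cdot\dim V_\lambda\cdot\Bigl(1+O\bigl(1/\min_{\tau,\,\alpha\in\Phi^+}\langle\alpha,\lambda_\tau+\eta\rangle\bigr)\Bigr).
\]
\end{enumerate}
\end{thmalph}

The trace in (1) is $\sum_\rho f(\rho)$, summed with multiplicity over the lifts of weight $\lambda$. For example, $f(\rho)$ can be the trace of $\rho(\mathrm{Frob}_v)$ in any algebraic representation of $G$. Part (1) is equivalent to the following implication, for all finite families $c_\lambda\in E$:
\[
\sum_\lambda c_\lambda\chi_\lambda\equiv0\pmod{p^n}\ \text{ on }G^\vee(\cO_K)
\quad\Longrightarrow\quad
\sum_\lambda c_\lambda\sum_{\rho\text{ of weight }\lambda}f(\rho)\equiv0\pmod{p^n}.
\]

For $v\mid p$, call $\br$ \emph{generic at $v$} if the finite height lifts of $\br|_{\Gamma_{F_v}}$ lie on a conjugation-stable, formally smooth, closed subscheme of the mod $\varpi$ lifting space of dimension $\dim G+[F_v:\Q_p]|\Phi^+|$. This holds at each smooth point of the reduced Emerton--Gee stack at which that stack has the expected dimension.

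\begin{thmalph}\label{thmB}
Let $G$ be simple and $p\gg_G0$. Let $\br$ be odd and generic at all $v\mid p$, with image between $[G(k_0),G(k_0)]$ and $G(k_0)$ for a subfield $k_0\subset k$. Let $\cS$ be smooth at all $v\in S$ prime to $p$. After adding finitely many Ramakrishna primes, $\cS$ becomes finite at $p$. Thus Theorem \ref{thmA} holds at a single level, independent of the weight.
\end{thmalph}

\begin{rmk}\ 
\begin{itemize}
\item Theorem \ref{thmB} gives unconditional examples for every simple $G$ that has odd involutions, including $E_8$. See \S\ref{examples}.
\item We expect every $\cS$ to be finite at $p$, but prove this only in the setting of Theorem \ref{thmB}. Our unconditional results therefore cover fewer $\br$ than \cite{FKP}.
\item Lifts are counted with their multiplicities in $R_\cS^\lambda[1/p]$. Standard conjectures predict that these equal $1$, and we do not prove that.
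\item The only global input to Theorem \ref{thmA} is the presentation in Lemma \ref{presentation}. The theorem is thus also a statement about local crystalline lifting rings.
\end{itemize}
\end{rmk}

\subsection{Strategy of proof}

The Frobenius of a Wach module has one pole, along a divisor $\xi_1$. We allow further poles along $\xi_2=\varphi(\xi_1)$, $\xi_3=\varphi(\xi_2)$, and so on, and attach to each a virtual character of $G^\vee$. This gives a cycle, which we evaluate in two ways.

\subsubsection*{Step 1: Integrality}
The divisors $\xi_i$ satisfy the congruences of the ghost components of a Witt vector. As a result, certain combinations of our cycles remain integral after division by powers of $p$. They are indexed by a free $\delta$-ring. Integrality means that the Hodge class of the cycle extends over the special fibre. It can be tested at generic points, where the geometry reduces to that of a torus, and it survives intersection with the global deformation space.

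\subsubsection*{Step 2: The generic fibre}
After inverting $p$, the extra poles can be moved back to $\xi_1$ without changing the Galois representation. Equivariant localization and the Weyl character formula identify the cycle with a combination of crystalline loci. Moving the poles collapses the free $\delta$-ring onto the ring of integer-valued polynomials on $\mf c$, which produces the measure.

\medskip

Several ingredients are borrowed. Multiple poles and partial Frobenius come from the theory of shtukas of Drinfeld and V.~Lafforgue \cite{Laf}. Degenerations of flag varieties and equivariant localization were applied to the Breuil--M\'ezard conjecture in \cite{Bar,FL}. The moduli of lattices follow Kisin \cite{Kis}, Pappas--Rapoport \cite{PR}, Kim \cite{Kim} and Levin \cite{Lev}. Describing families of cycles by Hodge classes with support is due to Ang\'eniol \cite{Ang}, and $\delta$-rings are due to Joyal. Lemma \ref{torus} was suggested by Contou-Carr\`ere duality.

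After preliminaries in \S\ref{prelim}, we carry out Step 1 in \S\S\ref{hecke}--\ref{wach} and Step 2 in \S\ref{generic}. Theorem \ref{thmA} is proved in \S\ref{main} and Theorem \ref{thmB} in \S\ref{examples}. The appendices contain the residue argument and a lemma on integer-valued polynomials.

\subsection{Notation and conventions}

In Theorem \ref{thmA}, $p\gg_G0$ means that $p$ exceeds twice each Coxeter number of $G$ and that the Killing form is perfect. Put
\[
\bG=\Res_{\cO_K\otimes\cO/\cO}G=\prod_\tau G,
\]
with split torus $\bT$, negative Borel subgroup $\mathbf B^-$ and Weyl group $\mathbf W$. We view elements of $\bG$ as matrices through the adjoint representation. Projecting $g-1$ orthogonally to the Lie algebra gives an equivariant map $\log\colon\bG\to\mathrm{Lie}\,\bG$ that is \'etale at $1$.

The ring $\mc C=\Z[X_*(\bT)]^{\mathbf W}$ has basis $\{\chi_\lambda\}$. It is the polynomial ring on the fundamental characters $x_{\tau,l}$, $1\le l\le r$, and $x_{\tau,l}$ is the function $y\mapsto\tau(y_l)$ on $\mf c$. It carries the automorphism $\sigma x_{\tau,l}=x_{\tau\sigma,l}$ and the Adams operation $\psi^p(e^\mu)=e^{p\mu}$.

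Theorem \ref{thmA} is unchanged if all weights are dualized or shifted by $\sigma$. We may therefore fix the sign and labelling of Hodge--Tate cocharacters as convenient, and we do so in \S\ref{generic}.

\section{Deformation theory preliminaries}\label{prelim}

Let $R$ be the completed tensor product of the lifting rings of the $\br|_{\Gamma_{F_v}}$ for $v\mid p$. A \emph{local lift} means a point of $R$. For dominant $\nu\in X_*(\bT)$ let $R^\nu$ be the $\cO$-flat crystalline quotient with Hodge--Tate cocharacter $\nu$. Thus $R_\cS^\lambda=R_\cS\otimes_RR^{\lambda+\eta}$. Set
\[
g_0=\#\{v\mid p\}\cdot\dim G,\qquad e_0=g_0+[F:\Q]\,|\Phi^+| .
\]
By \cite{Kis,BG}, the points of $R^\nu$ in finite $E$-algebras are exactly the crystalline lifts of type $\nu$. The ring $R^\nu[1/p]$ is regular and equidimensional. If it is non-zero, its dimension is $e_0$ for regular $\nu$ and is smaller otherwise.

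\begin{lemma}\label{presentation}
There is a presentation $R_\cS=R[[y_1,\dots,y_a]]/(f_1,\dots,f_b)$ with $b-a=e_0$.
\end{lemma}

\begin{proof}
We use the standard presentation of the ring framed above $p$ \cite[\S4]{BG}. Let $\mc L_v$ be $0$ for $v\mid p$, and the tangent space of the chosen condition at the other $v\in S$. Write $h^i_v=\dim H^i(\Gamma_{F_v},\br(\fg))$. The framed ring has $h^1_{\mc L}+\sum_{v\mid p}h^0_v$ generators over $R$. It has at most $h^1_{\mc L^\perp}+\sum h^2_v$ relations, the sum running over the unrestricted $v\in S$ prime to $p$. By the Greenberg--Wiles formula and oddness, the second number exceeds the first by $[F:\Q]|\Phi^+|$. Setting the $g_0$ framing variables equal to zero gives the claim.
\end{proof}

Give $\Z_p[[x]]$ the Lubin--Tate action of $\Z_p^\times$ for $\varphi(x)=px+x^p$. This is the cyclotomic period ring in a different coordinate. Put $u=x^{p-1}$, $\Lambda=\cO[[u]]$ and $\gamma=1+p\in\Z_p^\times$, and set
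\[
\xi_0=u,\qquad\xi_i=\varphi^{i-1}(u+p)\quad(i\ge1).
\]
For $i\ge1$, $\xi_i$ is an Eisenstein polynomial over $\Z_p$ of degree $p^{i-1}$, whose roots $\gamma$ permutes cyclically. Since $\gamma$ fixes the roots of $\xi_0$ and $\xi_1$ and has derivative $(1+p)^{p-1}$ at $0$, there is $w\in\Z_p[[u]]^\times$ with
\begin{equation}\label{basic}
\varphi(u)=u\xi_1^{p-1},\qquad\gamma(u)=u+wu\xi_1,\qquad\gamma(\xi_i)/\xi_i\in1+u\Lambda\quad(i\ge1).
\end{equation}
The multiplier $\epsilon$ of $\gamma$ at $\xi_1$ is congruent but not equal to $1$, so it is not a root of unity. Hence the completion of $\Lambda[1/p]$ at $\xi_1$ has a parameter $t$ with $\gamma(t)=\epsilon t$. We also write $t$ for the parameter $\varphi^{i-1}(t)$ at $\xi_i$.

Fontaine's equivalence for the cyclotomic $\Z_p$-extension attaches to a local lift over a finite ring $A$ a $\bG$-torsor $\mathbb D$ over $A((u))$, with commuting semilinear $\varphi$ and $\gamma$. Here and below $\varphi$ acts on $\cO_K$ through $\sigma$. Forgetting $\gamma$ corresponds to restricting to the absolute Galois group $\Gamma_\infty$ of the $\Z_p$-extension, place by place. A \emph{lattice} is a $\bG$-torsor $M$ over $A[[u]]$ with $M[1/u]=\mathbb D$. It is a \emph{Wach lattice} if $\gamma$ preserves $M$ and acts trivially on $M/u$.

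\begin{defn}\label{finiteheight}
A local lift over $k'[[t]]$ has \emph{finite height} if its reductions modulo $t^n$ have compatible Wach lattices $M_n$ such that the relative position of $M_n$ and $\varphi^*M_n$ is bounded independently of $n$.
\end{defn}

\begin{thm}[Wach, Berger {\cite[\S III.4]{Ber}}]\label{berger}
A local lift over a finite $E$-algebra $B$ is crystalline if and only if it has a Wach lattice $M^\natural$ over $\Lambda\otimes_\cO B$ with $\varphi^*M^\natural[1/\xi_1]=M^\natural[1/\xi_1]$. This lattice is unique, and its position relative to $\varphi^*M^\natural$ along $\xi_1$ gives the Hodge--Tate cocharacter.
\end{thm}

Berger proves this for linear representations, as an exact tensor equivalence. That gives the version with $B$-coefficients and $\bG$-structure. His modules descend from $x$ to $u$ because $\mu_{p-1}$ acts trivially modulo $x$.

\section{Hecke cycles}\label{hecke}

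Fix $m\ge2$ and $h\ge1$, and let $n$ be large in terms of $h$ and $G$. Put
\[
\xi=\xi_2\cdots\xi_m,\qquad z=\prod_{j=0}^{m-1}\varphi^j(u),\qquad\mf a=(z^n),\qquad\mf b=(z^n\xi^{2h}).
\]
Then $\varphi(z)=z(\xi_1\xi)^{p-1}$. For an $\cO$-algebra $A$ let $\Lambda_A=\varprojlim_j\Lambda/(u\xi_1\xi)^j\otimes A$. This is $A[[u]]$ when $p$ is nilpotent in $A$.

Let $\Gr^h$ be the projective $\cO$-scheme classifying $\bG$-torsors on $\Lambda_A$, trivialized away from $\xi$, that are locally given by $g\in\bG(\Lambda_A[1/\xi])$ with $\xi^hg^{\pm1}$ integral. We say that such $g$ has \emph{height $\le h$}. Let
\[
J=\Res_{(\Lambda/\mf b)/\cO}\bG,\qquad U=\ker(J\to\bG),
\]
where the map is reduction modulo $u$. An element $C\in U$ is the matrix of a semilinear action of $\gamma$ that is trivial modulo $u$. Define the closed subscheme
\[
H=\{(C,g)\in U\times\Gr^h: g^{-1}C\gamma(g)\text{ is integral and}\equiv1\bmod u\}.
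\]
The group $J$ acts on $H$ by $j(C,g)=(jC\gamma(j)^{-1},jg)$.

\subsection{The cycles}\label{cycles}

Over $E$ these objects factor over the points $\xi_i$. Write $U_i,J_i,\Gr_i,H_i$ for the factors, and let $i\ge2$. Over $\overline E$, a point of $[U_i/J_i]$ is a torsor over a truncation of $\overline E[[t]]$ with a semilinear action of $\gamma^{p^{i-1}}$. Call the point \emph{general} if the action at $t=0$ is conjugate to some $y\in\bT$ with centralizer $\bT$, and if $\alpha(y)\ne\epsilon^j$ for all roots $\alpha$ and all $j$ in a sufficiently large finite range. This is a dense open condition.

Solving order by order in $t$ shows that a general action is gauge equivalent to the constant $y$, by a gauge that is unique up to the normalizer of $\bT$. In this gauge the lattices $t^\mu$, $\mu\in X_*(\bT)$, are stable. So for $a=\sum a_\mu e^\mu\in\mc C$ and $h$ large, $\sum a_\mu[t^\mu]$ is a well-defined family of $0$-cycles, with support finite \'etale over the general locus. Let $Z_i(a)$ be its closure in $H_i$.

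For $\ta=a_2\otimes\dots\otimes a_m$ let $Z(\ta)$ be the closure in $H$ of $U_0\times U_1\times\prod_iZ_i(a_i)$. Extend this linearly to
\[
\mc C^{\otimes(m-1)}\otimes\Q_p=\Q_p[x^{(2)},\dots,x^{(m)}],
\]
where $x^{(i)}$ denotes the fundamental characters in the factor attached to $\xi_i$. We always take $h$ large enough for the $\ta$ under consideration. The components of $Z(\ta)$ are $J$-stable and $\cO$-flat, and have the same dimension as $U$.

Put $\phi(x^{(i)})=x^{(i+1)}$ and $\delta(y)=(\phi(y)-y^p)/p$, and define
\[
\mc E_m=\Z_p\bigl[\delta^jx^{(2)}_{\tau,l}:0\le j\le m-2\bigr]\subset\Q_p[x^{(2)},\dots,x^{(m)}].
\]

\subsection{Integrality}

A \emph{horizontal cycle} on a noetherian $\cO$-scheme $X$ is an $E$-linear combination of integral $\cO$-flat closed subschemes of one dimension. Our convention on dimension is in Appendix \ref{residues}.

\begin{defn}\label{integral}
A horizontal cycle $Z$ is \emph{integral} if each generic point of the special fibre of its support lies in the image of a smooth map $X'\to X$ on which
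\[
Z|_{X'}=\sum_\mu c_\mu[\mc Z\otimes_{Q,q_\mu}\cO].
\]
Here the data are required to satisfy:
\begin{itemize}
\item $Q$ is an $\cO$-subalgebra of a finite product $\prod_\mu\cO$, with projections $q_\mu$;
\item the $c_\mu\in E$ satisfy $(\sum_\mu c_\mu q_\mu)(Q)\subset\cO$;
\item $\mc Z\subset X'\otimes Q$ is closed, is flat over $Q$ with regular closed fibres, and is equidimensional of the same dimension as $Z|_{X'}$.
\end{itemize}
\end{defn}

For example, $\frac1p([p]-[0])$ is integral on $\mathbb A^1_\cO$. Integrality is preserved by pullback along regular morphisms, and it descends along smooth surjections.

Write $\ta=\sum c_\mu e^\mu$ with $\mu=(\mu_2,\dots,\mu_m)$, and put $\xi^\mu=\prod_i\mu_i(\xi_i)\in\Gr^h(\cO)$.

\begin{lemma}\label{torus}
If $\ta\in\mc E_m$, there are $Q\subset\prod_\mu\cO$ and $q\in\Gr^h(Q)$ such that $q$ specializes to $\xi^\mu$ under $q_\mu$ and $(\sum c_\mu q_\mu)(Q)\subset\cO$.
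\end{lemma}

\begin{proof}
Choose a basis of $X_*(\bT)$, indexed by $l$, and an integer $e\ge\max|\mu_{i,l}|$. The polynomials $D_{\mu,l}=\prod_i\xi_i^{\mu_{i,l}+e}$ are monic divisors of $\xi^{2e}$. Let $Q$ be generated by their coefficients, regarded as functions of $\mu$, and by the idempotents that record their degrees. Over $Q$ there are then monic divisors $D_l$ of $\xi^{2e}$, and $(D_l/\xi^e)_l$ defines $q$.

Fix $N\ge1$ and take variables $v_{j,l}$ for $0\le j\le N$. Give the localization $\mc B=\Z_p[v]_{(p)}$ the Frobenius lift
\[
\phi(v_{0,l})=v_{0,l}^p,\qquad\phi(v_{j,l})=v_{j,l}(v_{j,l}+p)^{p-1}\quad(j\ge1).
\]
The units $y_l=v_{0,l}^{\deg\xi_2}\prod_{j\ge1}\xi_2(v_{j,l})$ define a $\mc B$-point $y$ of the dual torus, and $\phi^{i-2}(y_l)$ is the same expression with $\xi_i$ in place of $\xi_2$. Therefore
\[
\sum_\mu c_\mu\prod_l\Bigl(v_{0,l}^{\deg D_{\mu,l}}\prod_{j\ge1}D_{\mu,l}(v_{j,l})\Bigr)
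=\prod_{i,l}\phi^{i-2}(y_l)^e\cdot\ta(y,\phi y,\dots,\phi^{m-2}y).
\]
The right side lies in $\mc B$, because $\mc B$ is stable under $\delta$ and $\ta\in\mc E_m$. The left side is a polynomial, so its coefficients lie in $\Z_p$. These coefficients are the values of $\sum c_\mu q_\mu$ on a degree idempotent times a product of $N$ coefficients of each $D_l$. Since the $D_l$ are monic and $N$ is arbitrary, such elements span $Q$.
\end{proof}

\begin{prop}\label{heckeintegral}\ 
\begin{enumerate}
\item If $\ta\in\mc E_m$, then $Z(\ta)$ is integral.
\item If $m=3$ and $\ta=a\,\psi^p(a')\otimes1-a\otimes a'$ with $a,a'\in\mc C$, then the special fibre of $Z(\ta)$ is the zero cycle.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_T\subset U$ be the subgroup of $\bT$-valued points, and consider
\[
\Psi\colon J\times U_T\to U,\qquad(j,C)\mapsto jC\gamma(j)^{-1}.
\]
Take $C\equiv1+u\Theta\bmod u^2$ in $U_T(\bar k)$ with $d\alpha(\Theta)\notin\mathbb F_p$ for all roots $\alpha$. On the $\alpha$-root space, the differential of $\Psi$ at $(1,C)$ is $Y\mapsto Y-\alpha(C)\gamma(Y)$. By \eqref{basic} it sends $u^j$ to $-(d\alpha(\Theta)+jw(0))u^{j+1}$ plus higher terms, so it is surjective. The torus directions are supplied by $U_T$. Hence the smooth locus $X^\circ$ of $\Psi$ contains $(1,C)$.

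We claim that the pullback of $Z(\ta)$ to $X^\circ\times\Gr^h$ is
\begin{equation}\label{graphs}
\sum_\mu c_\mu\bigl[\text{graph of }(j,C)\mapsto j\xi^\mu\bigr].
\end{equation}
By flatness, all components of both cycles dominate the irreducible scheme $X^\circ$. The two cycles agree by definition where $C$ is general, and the claim follows.

Next we show that this chart meets every component of the special fibre. Let $H_\nu\subset H_k$ be the preimage of the orbit of $u^\nu$ in $\Gr^h_k$. In characteristic $p$ we have $\gamma(u)/u\equiv1\bmod u$. So the fibre of $H_\nu$ over $u^\nu$ is the image in $U_k$ of $\mc K_1\cap u^\nu\mc K_1u^{-\nu}$, where $\mc K_1$ is the first congruence subgroup. This fibre is irreducible of codimension $\sum_\alpha\max(0,\langle\alpha,\nu\rangle)$, which is the dimension of the orbit. Thus $H_\nu$ is irreducible of dimension $\dim U_k$.

The special fibre of the support of $Z(\ta)$ is pure of that dimension, so each of its generic points is the generic point of some $H_\nu$. The image of $X^\circ\times\Gr^h$ in $U\times\Gr^h$ is open and contains $(C,u^\nu)\in H_\nu$. It therefore contains all these generic points.

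Part (1) now follows from \eqref{graphs} and Lemma \ref{torus}, with $\mc Z$ the graph of $(j,C)\mapsto jq$. For (2), $\xi^\mu$ reduces to $u^{p(\mu_2+p\mu_3)}$. The sum of the $c_\mu$ with a given value of $\mu_2+p\mu_3$ is zero, so the special fibre of \eqref{graphs} vanishes.
\end{proof}

\section{Moduli of Wach lattices}\label{wach}

\subsection{A model of finite type}\label{model}

Let $\mathbf I(A)\subset\bG(\Lambda_A)$ be the group of elements that lie in $\mathbf B^-$ modulo $u$, and let $\bar{\mathbf I}$ be its smooth quotient modulo $\mf a$. By \eqref{basic} and the bound on $p$, the formula
\[
\varphi_\eta(g)=\xi_1^{-\eta}\varphi(g)\xi_1^\eta
\]
defines a homomorphism $\mathbf I(A)\to\bG(\Lambda_A)$. With $\mf n=(p,u)$, the formula for $\varphi(z)$ gives
\begin{equation}\label{contract}
g\equiv1\bmod\mf a\mf n^j\quad\Longrightarrow\quad\varphi_\eta(g)\equiv1\bmod\mf b\mf n^{j+1}.
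\end{equation}

A \emph{flag} on a $\bG$-torsor $M$ over $\Lambda_A$ is a $\mathbf B^-$-reduction of $M/u$. It determines a modification $M'$ of $\varphi^*M$ along $\xi_1$: if $\mathbf e$ is a basis adapted to the flag, then $M'$ has basis $\mathbf e'=\varphi^*\mathbf e\cdot\xi_1^\eta$. An action of $\gamma$ on $M$ with matrix $C\equiv1\bmod u$ induces one on $M'$ with matrix
\[
\varphi_\eta(C)\,\varepsilon\equiv1\bmod u,\qquad\varepsilon=(\gamma(\xi_1)/\xi_1)^\eta .
\]

Let $P\to\Gr^h$ be the bundle of trivializations modulo $\mf a$ of the universal torsor. By \eqref{contract}, $\bar{\mathbf I}$ acts on $P$ by $g\mapsto\varphi_\eta(\kappa)^{-1}g\kappa$.

\begin{lemma}\label{straighten}
If $p$ is nilpotent in $A$, then $[P/\bar{\mathbf I}](A)$ is the groupoid of flagged torsors $M$ with an isomorphism $M[1/u]\cong M'[1/u]$ of height $\le h$.
\end{lemma}

\begin{proof}
Locally write $\mathbf e=\mathbf e'g$. By \eqref{contract}, the map $\kappa\mapsto g^{-1}\varphi_\eta(\kappa)g$ is a contraction of the congruence subgroup of level $\mf a$. Hence $\kappa\mapsto g^{-1}\varphi_\eta(\kappa)^{-1}g\kappa$ is a bijection of that subgroup. So changes of basis that are trivial modulo $\mf a$ act simply transitively on the representatives of a point of $P$.
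\end{proof}

Let $H_P\subset U\times P$ be the preimage of $H$. For $(C',g)\in H_P$ put
\[
C=g^{-1}C'\gamma(g)\bmod\mf a,\qquad C''=\varphi_\eta(C)\varepsilon\bmod\mf b,\qquad s_1=\log(C'C''^{-1})\in\mathrm{Lie}\,U .
\]
Then $s_1$ is a section of a vector bundle on $[H_P/\bar{\mathbf I}]$. Let $\mc W$ be the locus $C'=C''$, which is open and closed in the zero scheme of $s_1$.

\subsection{Lattices in the universal lift}

Choose $c$, depending only on $h$ and $G$, so that the Frobenius of any $M$ as in Lemma \ref{straighten} and its inverse become integral after multiplication by $(\xi_1\xi)^c$. Consider the finite $\Gamma_\infty$-modules whose \'etale $\varphi$-module is spanned by a finite $\Lambda\otimes\cO_K$-submodule with this property. They form a class closed under sums and subquotients. The contraction argument of Lemma \ref{straighten} shows that only finitely many of them are killed by $\varpi$ and have a given length. Hence the lifts of $\br|_{\Gamma_\infty}$ whose adjoint representation lies in this class are pro-represented by a complete \emph{noetherian} local ring $R_\infty$; compare \cite{Kim}.

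As in \cite[\S1]{Kis} and \cite[\S2]{Lev}, the flagged lattices of height $\le h$ in the universal $\mathbb D$ form a bounded closed formal subscheme of an affine flag variety. It is the completion of a projective $R_\infty$-scheme $\mc K$. By Lemma \ref{straighten} and formal GAGA there is a morphism $\mc K\to[P/\bar{\mathbf I}]$.

To deform a closed point of $\mc K$ is to deform its image and to lift the framing of the resulting Galois representation. So this morphism is formally smooth of relative dimension $g_0$ at closed points. By excellence it is a regular morphism. Put
\[
\mc H=\mc K\times_{[P/\bar{\mathbf I}]}[H_P/\bar{\mathbf I}].
\]
This is a quasi-projective $R_\infty$-scheme.

We also need coordinates on $\mc H$ that recover the action of the full Galois group. At each $v\mid p$ choose a lift $\tilde\gamma\in\Gamma_{F_v}$ of $\gamma$ that generates a copy of $\Z_p$. Let $L=\Hom(\gamma^*M,M)$, formed in the adjoint representation. Under Fontaine's equivalence, a $\varphi$-invariant element of $L$ is a matrix intertwining $\rho|_{\Gamma_\infty}$ with its $\tilde\gamma$-conjugate.

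\begin{lemma}\label{period}
There is an $\cO_{\mc K}$-linear map $\ell$ from $L/\mf a$ to matrices which, over any base on which $\mf m_{R_\infty}$ is nilpotent, sends a $\varphi$-invariant element of $L$ to the corresponding matrix.
\end{lemma}

\begin{proof}
Work at one place. Fontaine's comparison embeds $L$ in matrices with entries in the completed tensor product of the base with $W(\mathbb C_p^\flat)$. The module $z^{2c}L$ is $\varphi$-stable and bounded. Since $\varphi$ raises Witt coordinates to the $p$th power, its entries have coefficients in $A_{\inf}$.

The $\Z_p$-module $z^{-2c}A_{\inf}/zA_{\inf}$ is complete and torsion-free, and $1$ is not divisible by $p$ in it. Choose a linear functional to $\Z_p$ that sends $1$ to $1$, and apply it to the entries. For $n>2c$ the resulting map kills $\mf aL$. It is functorial in the base, so it algebraizes on $\mc K$.
\end{proof}

Fix a lift $\rho_0$ of $\br(\tilde\gamma)$ to $\cO$, and a matrix $Y$ of variables. The ring $R_\infty[[Y]]$ surjects onto the quotient of $R$ cut out by the condition defining $R_\infty$, with $Y\mapsto\rho(\tilde\gamma)-\rho_0$. Let $A$ be a power series ring over $\cO$ surjecting onto $R_\infty[[Y,y_1,\dots,y_a]]$. Lift to $A$ the images of $f\in R_\cS$ and of the relations $f_j$ of Lemma \ref{presentation}. On
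\[
X=\mc H\otimes_{R_\infty}R_\infty[[Y,y_1,\dots,y_a]]
\]
consider the section $s=(s_1,s_2,s_3)$, where
\[
s_2=Y+\rho_0-\ell(C),\qquad s_3=(f_1,\dots,f_b).
\]
Let $W$ be the projective $R$-scheme of flagged \emph{Wach} lattices of height $\le h$, and put $W_\cS=W\otimes_RR_\cS$.

\begin{prop}\label{zerolocus}
After removing from $X$ a closed subset that misses the fibre over $\mf m_A$, the zero scheme of $s$ is $W_\cS$. If $\cS$ is finite at $p$, the image of $W_\cS$ in $\Spec A$ is finite over $\cO$.
\end{prop}

\begin{proof}
Work first modulo a power of $\mf m_A$. The equation $s_1=0$ means that $C'=C''$. By \eqref{contract}, the map $C\mapsto g^{-1}\varphi_\eta(C)\varepsilon\gamma(g)$ then has a unique fixed point among the lifts of $C$ modulo $\mf a$. So a zero of $s_1$ is the same as an action of $\gamma$ on $M$ that commutes with $\varphi$ and is trivial modulo $u$.

By Lemma \ref{period}, the equation $s_2=0$ says that this action extends $\rho|_{\Gamma_\infty}$ to a local lift of $\br$ with $\rho(\tilde\gamma)=\rho_0+Y$. Finally $s_3=0$ cuts out $R_\cS$. Thus the zero scheme has the same completion as $W_\cS$. Its closed fibre is proper, so by \cite[5.5.1]{EGA} it is the disjoint union of $W_\cS$ and a part with empty closed fibre.

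The image of $W_\cS$ is closed. If its special fibre contained a curve, properness would lift a finite cover $\Spec k'[[t]]$ of that curve to $W_\cS$. This would give a non-constant deformation of finite height. So the special fibre is a point, and the image is finite over $\cO$.
\end{proof}

Assume from now on that $\cS$ is finite at $p$. The $J$-stable cycle $Z(\ta)$ pulls back to a cycle $Z_X(\ta)$ on $X$, from which we discard the components that miss $W_\cS$. Its relative dimension over $\cO$ is
\[
\dim_\cO U+[F:\Q]|\Phi^+|+g_0+\#Y+a ,
\]
where the second term comes from the flag and $\#Y$ is the number of entries of $Y$. By Lemma \ref{presentation} this is the rank of the bundle in which $s$ lies. \emph{This is where oddness is used.} Appendix \ref{residues} therefore defines a number $\langle f,Z_X(\ta)\rangle\in E$. Propositions \ref{heckeintegral} and \ref{residue} give the following.

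\begin{cor}\label{stepone}
If $\ta\in\mc E_m$, then $\langle f,Z_X(\ta)\rangle\in\cO$. If $\ta=a\,\psi^p(a')\otimes1-a\otimes a'$, then $\langle1,Z_X(\ta)\rangle=0$.
\end{cor}

\section{Generic fibres}\label{generic}

Let $\Fl=\coprod_\nu\Fl_\nu$ be the scheme of filtrations on the trivial $\bG$-torsor. For each $i\ge1$ it is also the scheme of $\gamma$-stable lattices at $\xi_i$ in the constant torsor. Indeed, a lattice stable under $\gamma^{p^{i-1}}$ is graded by powers of $t$, so it is the Rees lattice of a filtration, and stability under $\gamma$ makes this filtration constant.

Let $\mc D$ be the $E$-stack of triples $(D,\varphi_D,\Fil)$, where $D$ is a $\bG$-torsor, $\varphi_D\colon\sigma^*D\cong D$, and $\Fil$ is a filtration on $D$. Let $\mc D_\nu$ be the part of type $\nu$.

\subsection{The model}

Suppose that $\ta=a_2\otimes\dots\otimes a_m$, with each $a_i$ a sum over one $\mathbf W$-orbit. Then $Z(\ta)$ is a reduced subscheme. Let $[\mc W]_{\ta}\in G_0(\mc W_E)$ be the class of the Koszul complex of $s_1$ tensored with the pullback of $\cO_{Z(\ta)}$.

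The action of $\gamma$ on the Rees lattice defines a map $\Fl\to[U_i/J_i]$ to a smooth stack. The derived pullback of $\cO_{Z_i(a_i)}$ along it is a $\bG$-equivariant class $\mc T_i$ on $\Fl\times\Fl$. Its support is proper over the first factor.

\begin{lemma}\label{chains}
The stack $\mc W_E$ classifies $(D,\varphi_D)$ together with filtrations $\Fil_1,\dots,\Fil_m$, where $\Fil_1$ has type $\eta$ and consecutive filtrations differ by height $\le h$. The class $[\mc W]_{\ta}$ is the iterated derived product of the kernels $\mc T_2,\dots,\mc T_m$, starting from $\cO_{\Fl_\eta}$, with the labels of $\mc T_i$ shifted by $\sigma^i$.
\end{lemma}

\begin{proof}
Over $E$, a point of $[P/\bar{\mathbf I}]$ consists of a truncated torsor $M_0$ at $\xi_0$, an isomorphism $\varphi^*M_0\cong M_0$, a flag, and successive modifications $M_i$ of $\varphi^*M_{i-1}$ at $\xi_i$ for $2\le i\le m$. The torsor $M_1$ is determined by the flag. We impose $C'=C''$ at one point after another.

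At $\xi_0$, the element $\gamma$ acts on $u^j/u^{j+1}$ by a scalar different from $1$ for $j\ge1$. So an action that is trivial modulo $u$ identifies $M_0$ uniquely with the constant torsor on $D=M_0/u$. The equation says that Frobenius is constant. The solution stack of pairs $(D,\varphi_D)$ is smooth, of codimension equal to the number $\dim U_0$ of equations. This part of the Koszul complex is therefore a resolution.

At $\xi_i$ with $i\ge1$, the equation says that $C'$ is the action induced from $M_{i-1}$. It cuts out a section of a bundle with fibre $U_i$, so its Koszul complex computes derived pullback along that section. Now $M_i[1/t]$ is the constant torsor on $(\sigma^i)^*D$. Thus $M_i$ is a filtration $\Fil_i$ on $D$, with labels shifted by $\sigma^i$, and $\varphi^*M_{i-1}$ corresponds to $\Fil_{i-1}$. The flag corresponds to $\Fil_1\in\Fl_\eta=\bG/\mathbf B^-$.
\end{proof}

Define the \emph{collapse} of $\ta$ to be
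\[
\pi(\ta)=\prod_{i=2}^m\sigma^i(a_i)\in\mc C,
\]
and extend $\pi$ linearly. Let $\mathrm{pr}\colon\mc W_E\to\mc D$ be the proper map that keeps only $\Fil_m$. Since $\Fl_\nu$ is homogeneous, $\mathrm{pr}$ is a fibre bundle over $\mc D_\nu$ and the equivariant sheaves representing $[\mc W]_{\ta}$ are flat over $\mc D_\nu$. So $R\mathrm{pr}_*[\mc W]_{\ta}$ is a virtual vector bundle on each $\mc D_\nu$, and its formation commutes with any base change.

\begin{prop}\label{rank}
The rank of $R\mathrm{pr}_*[\mc W]_{\ta}$ on $\mc D_{\lambda+\eta}$ is the coefficient of $\chi_\lambda$ in $\pi(\ta)$.
\end{prop}

\begin{proof}
We work in $\bT$-equivariant $K$-theory over $\overline E$ and use the localization theorem \cite{Tho}. The kernel $\mc T_i$ defines an operator on the $K$-theory of $\Fl$, linear over the representation ring of $\bT$. Writing $a_i=\sum a_\mu e^\mu$, we claim that this operator is
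\[
[t^\nu]\longmapsto\sum_\mu a_\mu[t^{\nu+\mu}].
\]
The action of $\gamma$ on the lattice $t^\nu$ is a $\bT$-valued point of $U_i$, and the image of $[t^\nu]$ is the derived fibre of $\cO_{Z_i(a_i)}$ at that point. The $\bT$-valued points form a product of copies of $\mathbb G_a$ and $\mathbb G_m$ on which $\bT$ acts trivially. By homotopy invariance, the class of this fibre in the Grassmannian is the same as at a general $\bT$-valued point. There it is given by the displayed formula. Finally, the equivariant $K$-theory of a finite union of flag varieties is torsion-free, so by localization it injects into that of the Grassmannian. This proves the claim.

Let $\Delta$ be the alternating sum of the exterior powers of the cotangent space of $\Fl_\nu$ at $t^\nu$, for $\nu$ dominant and regular. It does not depend on $\nu$, and $\Delta/w\Delta$ is $\sgn(w)$ times a character for each $w\in\mathbf W$. Localization gives $[\cO_{\Fl_\eta}]=\sum_w[t^{w\eta}]/w\Delta$. Writing $\pi(\ta)=\sum b_\mu e^\mu$, we find that the pushforward is
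\[
\sum_{w,\mu}b_\mu[t^{w\eta+\mu}]/w\Delta .
\]
Its fibre at $t^{\lambda+\eta}$ has character $\sum_wb_{\lambda+\eta-w\eta}\,\Delta/w\Delta$, and hence rank $\sum_w\sgn(w)b_{\lambda+\eta-w\eta}$. By the Weyl character formula this is the coefficient of $\chi_\lambda$.
\end{proof}

\subsection{Comparison with crystalline lifts}

Let $\mc X=\coprod_\nu\Spec R^\nu[1/p]$, where $\nu$ runs over a sufficiently large bounded set. Completing the lattice $M^\natural$ of Theorem \ref{berger} at $\xi_0$ and $\xi_1$ gives a point of $\mc D$, as in Lemma \ref{chains}. We normalize Hodge--Tate cocharacters so that points of $R^\nu$ give points of $\mc D_\nu$.

\begin{prop}\label{cartesian}
There is an isomorphism $W_E\cong\mc X\times_{\mc D}\mc W_E$ over $\Spec R[1/p]$ and $\mc W_E$.
\end{prop}

\begin{proof}
Let $B$ be a finite local $E$-algebra. A $B$-point of $W$ is a local lift together with a flagged Wach lattice over $\Lambda\otimes B$ of height $\le h$; compare \cite[1.6.4]{Kis}. To see this we must descend such a lattice to an order in $B$. If $B$ is a field, the lattice and the integral \'etale module glue to a torsor on the punctured spectrum of $\cO_B[[u]]$. This torsor extends by purity, and the flag extends by properness. In general, choose bases that are integral modulo the nilradical. All matrices involved are then defined over an order.

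The same holds for the projective $R$-scheme $W^\natural$ of Wach lattices whose Frobenius has bounded poles along $\xi_1$ only. A proper morphism between the schemes at hand that is bijective on $B$-points for all $B$ is an isomorphism. So $W^\natural_E\cong\mc X$ by Theorem \ref{berger}, and this defines the morphism $\mc X\to\mc D$.

Given a $B$-point $M$ of $W$, modify $M$ at $\xi_1,\dots,\xi_{m-1}$, replacing each $\Fil_i$ by $\Fil_m$. The result $M^\natural$ is a Wach lattice, and it agrees with $\varphi^*M^\natural$ away from $\xi_1$. So the lift is crystalline, and its image in $\mc D$ is $(D,\varphi_D,\Fil_m)$. Conversely, a crystalline lift and a chain of filtrations ending in its own determine $M$ by the reverse modification. This is a bijection on $B$-points.

To see that it is algebraic, take the closed subscheme of $W\times_RW^\natural$ on which $M$ and $M^\natural$ lie within a fixed large power of $\xi_1\cdots\xi_{m-1}$ of each other. On its generic fibre the two lattices agree at $\xi_0$ and at $\xi_m$. That generic fibre therefore maps to both sides of the asserted isomorphism. Both maps are proper and bijective on $B$-points.
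\end{proof}

Taking $m=2$ and $h$ large, we see that $\Spec R^\nu$ lies in the closed image of $W$. By Proposition \ref{zerolocus}, each $R_\cS^\lambda$ is finite over $\cO$. We can therefore define a linear map
\[
\Theta_f\colon\mc C\otimes E\to E,\qquad\Theta_f(\chi_\lambda)=\tr\bigl(f\mid R_\cS^\lambda[1/p]\bigr).
\]

\begin{cor}\label{steptwo}
For all $\ta$ we have $\langle f,Z_X(\ta)\rangle=\Theta_f(\pi(\ta))$.
\end{cor}

\begin{proof}
By linearity we may take $\ta$ to be a tensor product of orbit sums. The equations $s_2$ define a graph, and $R_\infty[Y]\to R_\infty[[Y]]$ is flat. So $W\to\mc W$ is flat, and the Koszul complex of $(s_1,s_2)$ gives the pullback of $[\mc W]_{\ta}$ to $W_E$. By Propositions \ref{rank} and \ref{cartesian}, its pushforward to $\mc X$ is a virtual vector bundle. Its rank on $\Spec R^{\lambda+\eta}[1/p]$ is the coefficient of $\chi_\lambda$ in $\pi(\ta)$.

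It remains to impose the $b$ equations $s_3$ on the regular rings $R^\nu[[y]][1/p]$, for the $\nu$ that occur. These equations have finitely many zeros. If $\nu=\lambda+\eta$, the ring has dimension $b$, so the equations form a regular sequence and their Koszul complex resolves $R_\cS^\lambda[1/p]$. If $\nu$ is irregular, the dimension is less than $b$, so the Koszul complex has Euler characteristic zero at each point.
\end{proof}

\section{Proof of the main theorem}\label{main}

\begin{proof}[Proof of Theorem \ref{thmA}]
Finiteness was shown in \S\ref{generic}.

(1) By Corollaries \ref{stepone} and \ref{steptwo}, $\Theta_f(\pi(\mc E_m))\subset\cO$ for all $m$. By Lemma \ref{intvalued}, $\Theta_f(a)\in\cO$ for every $a\in\mc C\otimes E$ that is $\cO$-valued on $\mf c$. By the same lemma these functions are dense in $C(\mf c,\cO)$. So $\Theta_f$ extends uniquely to an $\cO$-valued measure.

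(2) The same corollaries show that $\Theta_1$ kills the ideal $\mc J\subset\mc C$ generated by the elements $\psi^px-\sigma x$, where $x$ runs over the fundamental characters. Filter $\mc C$ by the height of weights. The leading term of $\psi^px-\sigma x$ is $x^p$, so $\mc C/\mc J$ is finite over $\Z$. Since $\psi^px\equiv x^p\bmod p$, the Jacobian of these relations is invertible modulo $p$. Thus $\mc C/\mc J$ is \'etale at $p$, and $(\mc C/\mc J)\otimes\Q$ is reduced. Its complex points are the elements of $\Sigma$. So $\Theta_1$ is a unique linear combination of the evaluations at these points. The coefficient $m(1)$ is rational, since $1$ is a rational point.

(3) The ring $R^{\lambda_0+\eta}[[y]]$ has dimension $b+1$. Hence the finite $\cO$-algebra $R_\cS^{\lambda_0}$ has dimension at least $1$, and $n(\lambda_0)>0$.

The classes in $\Sigma$ have finite order, so they lie in a compact form of $\prod_\tau G^\vee$. Let $\theta\ge0$ be a non-zero smooth class function on this compact group, supported close to $1$. Then $\theta*\theta^*=\sum_\lambda\theta_\lambda\chi_\lambda$, with all $\theta_\lambda\ge0$ and $\theta_{\lambda_0}>0$. This function vanishes on $\Sigma\setminus\{1\}$, so by (2)
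\[
m(1)\,(\theta*\theta^*)(1)=\sum_\lambda\theta_\lambda\,n(\lambda)>0 .
\]
Thus $m(1)>0$.

Next we treat the central terms. The matrix of $\varphi$ on the \'etale module of $\br$ over $\bar k((u))$ has a class in $\pi_1(\bG)$, given by its connected component in the loop group. A change of basis alters this class by an element of $(p-\sigma)\pi_1(\bG)$. Reducing an integral Wach lattice shows that the class determines $\lambda$ in $\pi_1(\bG)/(p-\sigma)$ whenever $R^{\lambda+\eta}\ne0$. This proves the vanishing statement.

The group $\pi_1(\bG)/(p-\sigma)$ is dual to the group $Z_0$ of central elements of $\Sigma$. So $n(\lambda)\lambda(\zeta)=n(\lambda)\lambda_0(\zeta)$ for all $\lambda$ and all $\zeta\in Z_0$. Uniqueness in (2) gives $m(\zeta)=\lambda_0(\zeta)^{-1}m(1)$. For $\lambda$ in the class of $\lambda_0$, the central terms of (2) therefore sum to $m\dim V_\lambda$ with $m=|Z_0|\,m(1)$.

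Finally let $s$ be non-central. The Weyl character formula bounds $|\chi_\lambda(s)|$ by a constant times a sum of products of the numbers $\langle\alpha,\lambda_\tau+\eta\rangle$. Each product omits at least one of the factors in the Weyl dimension formula. This gives the error term.
\end{proof}

\section{Examples}\label{examples}

We use Ramakrishna's method in the form given in \cite[Proposition 5.2 and Theorem 6.4]{Pat}. Let $p\gg_G0$ and $[F(\zeta_p):F]=p-1$, and let $\br$ have image as in Theorem \ref{thmB}. Let subspaces $\mc L_v\subset H^1(\Gamma_{F_v},\br(\fg))$, $v\in S$, be given such that the Selmer and dual Selmer groups have equal dimension. Then both groups vanish after adding finitely many primes with the Ramakrishna condition. That condition is formally smooth of relative dimension $\dim G$. The argument that kills these groups uses nothing about the $\mc L_v$ except their dimensions.

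\begin{proof}[Proof of Theorem \ref{thmB}]
The degree condition holds because $p$ is unramified in $F$. For $v\mid p$, let $\bar R_v$ be the formally smooth quotient provided by genericity, and let $\mc L_v$ be the image of its tangent space in $H^1$. This tangent space contains the coboundaries, so
\[
\dim\mc L_v=h^0_v+[F_v:\Q_p]|\Phi^+| .
\]
At the other $v\in S$, let $\mc L_v$ be the tangent space of the given condition, which has dimension $h^0_v$. By oddness the Selmer and dual Selmer groups have equal dimension. Add primes to $\cS$ to kill them. Then $R_\cS\otimes_R\widehat\bigotimes_v\bar R_v$ is a $k$-algebra with zero tangent space, so it equals $k$. Every deformation of finite height factors through it, and is therefore constant.
\end{proof}

\begin{eg}
Let $G$ be simple with $-1$ in its Weyl group, so that $G$ has odd involutions. Let $K_0/\Q_p$ be unramified of degree at least $|\Phi^+|+2$. Lin \cite[Proposition 14.2 and its proof]{Lin} shows that the reduced Emerton--Gee stack of $G$ over $K_0$ is equidimensional of dimension $[K_0:\Q_p]|\Phi^+|$. A lift of finite height defines a morphism from $\Spec k'[[t]]$ to this stack. So every point of its dense smooth locus is generic in our sense.

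Consider the Borel-valued representations whose root characters are neither trivial nor cyclotomic. They form families of full dimension, so some of them are smooth points. They have ordinary crystalline lifts of regular weight \cite[\S4]{Pat}. Fix one such smooth point.

The potential inverse Galois theorem with local conditions \cite[Proposition 3.2]{Cal} gives a totally real field $F$, with $F_v\cong K_0$ for all $v\mid p$, and an odd surjection $\br\colon\Gamma_F\to G(k)$ with this local behaviour. After a solvable totally real extension, split above $p$ and disjoint from the field of $\br$, we may assume that $\br$ is unramified outside $p$. Theorem \ref{thmB} applies.

For $G=E_8$ there is no congruence condition on $\lambda$. At one fixed level, $\br$ then has crystalline lifts of every sufficiently regular weight. Along the ray $\lambda=j\eta$ their number, with multiplicity, is asymptotic to $m\cdot j^{120[F:\Q]}$.
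\end{eg}

\appendix

\section{Residues of integral cycles}\label{residues}

Let $A=\cO[[z_1,\dots,z_e]]$. The dimension of an integral $A$-scheme of finite type means the dimension of the closure of its image in $\Spec A$, plus the transcendence degree of the function field extension.

Let $X$ be a quasi-projective $A$-scheme, and let $s$ be a section of a vector bundle of rank $N$ on $X$. Suppose that the zero scheme $W$ of $s$ is proper over $A$, with image finite over $\cO$. For a horizontal cycle $Z=\sum c_i[Z_i]$ of dimension $N+1$ and $f\in A$, put
\[
\langle f,Z\rangle=\sum_{i,j}(-1)^jc_i\tr\bigl(f\mid\mathbb H^j(X,\Kos(s)\otimes\cO_{Z_i})[1/p]\bigr).
\]
The hypercohomology groups are finite $\cO$-modules.

\begin{prop}\label{residue}
The number $\langle f,Z\rangle$ can be computed from any combination of coherent sheaves of dimension $\le N+1$ whose cycle is $Z$. Moreover:
\begin{enumerate}
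\item if $Z$ is integral, then $\langle f,Z\rangle\in\cO$;
\item if the special fibre of $Z$ is the zero cycle, then $\langle1,Z\rangle=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The bundle is pulled back along an immersion of $X$ into the product over $A$ of a projective space and a Grassmannian. The section $s$ lifts this immersion to the total space of the bundle. Choose an open subset $Y$ of the total space in which $X$ is closed, and let $Y_0\subset Y$ be the zero section. Then $Y$ and $Y_0$ are smooth over $A$, we have $W=X\cap Y_0$, and $\Kos(s)$ is the restriction of a resolution of $\cO_{Y_0}$. Let $c$ be the codimension of $Z$ in $Y$. It equals the relative dimension of $Y_0$ over $\cO$.

On a regular scheme, the codimension filtration on rational $K$-theory with supports is multiplicative \cite[\S5]{GS}. This has three consequences.
\begin{itemize}
\item Sheaves of codimension greater than $c$ on $Y_E$ have zero product with $[\cO_{Y_0}]$. This proves the first assertion.
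\item In case (2), $\sum c_i[\cO_{Z_i}/\varpi]$ has codimension at least $c+2$ on $Y$, so its product with $[\cO_{Y_0}]$ is zero. The Euler characteristic of this product is $\langle1,Z\rangle$. This proves (2).
\item On the generic fibre, $\sum c_i[\cO_{Z_i}]\cdot[\cO_{Y_0}]=\sum n_y[y]$ for closed points $y$ of $W_E$. Thus $\langle f,Z\rangle=\sum n_y\mathrm{Tr}_{E(y)/E}f(y)$.
\end{itemize}

For (1), let $\Omega^1$ denote the locally free sheaf of differentials over $\cO$ that are continuous on $A$. In characteristic $0$ the Atiyah class gives a Chern character with supports $\ch_c$, with values in local cohomology of $\Omega^c$ \cite{ALJ}. It is additive and commutes with derived pullback. Up to a universal sign, it sends the quotient by a regular sequence $g_1,\dots,g_c$ to the symbol
\begin{equation}\label{symbol}
\begin{bmatrix}dg_1\wedge\dots\wedge dg_c\\ g_1,\dots,g_c\end{bmatrix}.
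\end{equation}
Let $|Z|$ be the support of $Z$, and put $\omega=\sum c_i\ch_c(\cO_{Z_i})\in H^c_{|Z|_E}(Y_E,\Omega^c)$.

We claim that $\omega$ extends to $H^c_{|Z|}(Y,\Omega^c)$. The obstruction lies in $H^{c+1}_{|Z|_k}(Y,\Omega^c)$. Since $Y$ is regular and $|Z|_k$ has pure codimension $c+1$, this group injects into the sum of its stalks at the generic points $y$ of $|Z|_k$.

Fix such a $y$, and take $X'$, $Q$ and $\mc Z$ as in Definition \ref{integral}. Locally $X'\to X$ extends to a smooth map $Y'\to Y$. Pullback to a generic point $y'$ of the fibre over $y$ is injective on the stalk. Indeed, the map of local rings is faithfully flat, and the pullback of $\Omega^c_Y$ is locally a summand of $\Omega^c_{Y'}$. We may treat the local factors of $Q$ separately.

Near $y'$, both $\mc Z$ and $Y'\otimes Q$ are $Q$-flat with regular closed fibre. So $\mc Z$ is cut out by a regular sequence $g_1,\dots,g_c$, which remains regular under each $q_\mu$. Taking differentials relative to $Q$, the symbol \eqref{symbol} lies in $H^c_{|\mc Z|}(Y',\Omega^c)\otimes_\cO Q$, where $|\mc Z|$ is the image of $\mc Z$ in $Y'$. Apply the $\cO$-valued functional $\sum c_\mu q_\mu$. The resulting class is defined over $\cO$. Its generic fibre is the pullback of $\omega$, since a class of degree $c$ with support of codimension $c$ is determined at generic points. So the obstruction vanishes at $y'$, and the claim follows.

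Restrict the extended class to $H^c_W(Y_0,\Omega^c_{Y_0})$ and multiply by $f$. Since $W$ is proper over $A$, the trace map of Grothendieck duality sends the result to $H^e_{W'}(\Spec A,\Omega^e)$. Here $W'$ contains the image of $W$ and is cut out by distinguished polynomials $P_1(z_1),\dots,P_e(z_e)$. The residue maps this last group to $\cO$. After inverting $p$, the restricted class is $\sum n_y\ch_c(\cO_y)$. The residue is therefore $\pm\sum n_y\mathrm{Tr}_{E(y)/E}f(y)=\pm\langle f,Z\rangle$, which proves (1).
\end{proof}

\section{Integer-valued class functions}

For $K=\Q_p$ the next lemma is the familiar fact that iterated Fermat quotients generate the integer-valued polynomials. We include the proof in general.

\begin{lemma}\label{intvalued}
Let $\mc A$ be the $\cO$-span of $\bigcup_m\pi(\mc E_m)$. Then $\mc A$ is the ring of all elements of $\mc C\otimes E$ that are $\cO$-valued on $\mf c$, and it is dense in $C(\mf c,\cO)$.
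\end{lemma}

\begin{proof}
The functions $x_{\tau,l}$ take values in $W(k)$, and $\pi$ intertwines $\phi$ with the Frobenius of $W(k)[1/p]$ acting on values. Since $W(k)$ is stable under $\delta$, we have $\mc A\subset C(\mf c,\cO)$.

The ring $\mc A$ is generated by the elements $y_{j,\tau,l}=\pi(\delta^jx^{(2)}_{\tau,l})$, and these satisfy
\[
y_{j,\tau\sigma,l}-y_{j,\tau,l}^p=p\,y_{j+1,\tau,l}.
\]
So there are maps
\[
k[y_{j,\tau,l}]/(y_{j,\tau,l}^p-y_{j,\tau\sigma,l})\twoheadrightarrow\mc A/\varpi\longrightarrow C(\mf c,k).
\]
The first ring is the ring of locally constant $k$-valued functions on $((\cO_K/p)^{\mathbb N})^r$. The map $y\mapsto(\delta^jy\bmod p)_j$ is a homeomorphism from $\cO_K$ onto $(\cO_K/p)^{\mathbb N}$, so the composite is bijective. Hence $\mc A/\varpi\cong C(\mf c,k)$.

Surjectivity gives density. Injectivity gives $\mc A\cap\varpi C(\mf c,\cO)=\varpi\mc A$. Since $\mc A[1/p]=\mc C\otimes E$, the lemma follows.
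\end{proof}

\end{document}
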